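\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{THEOREM}{Theorem}
\newtheorem{COROL}[THEOREM]{Corollary}
\newtheorem{LEMMA}[THEOREM]{Lemma}
\newtheorem{PROP}[THEOREM]{Proposition}
\theoremstyle{definition}
\newtheorem{REMARK}[THEOREM]{Remark}

\begin{document}

\title[The converse of Arnold's theorem]{Hyperbolic stagnation points and the converse of Arnold's stability theorem for the 2D Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider steady Euler flows on the flat two-dimensional torus whose vorticity is a nondecreasing function of the stream function. By Arnold's theorem, such a flow is stable if it is a nondegenerate maximum of the energy among isovortical flows. We prove a generic converse. If the energy has a saddle of any Morse index then, under nondegeneracy assumptions, an open and dense set of nearby monotone vorticity profiles gives steady flows with an unstable eigenvalue. The proof uses the long orbits near a hyperbolic stagnation point: a neutral mode that stays decoupled from them when the profile is varied must be a rigid translation.
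\end{abstract}

\maketitle

\section{Introduction}

Let $u=\nabla^\perp\psi$ be a smooth steady flow of an ideal fluid on $\T^2=\R^2/2\pi\mathbb Z^2$ with a monotone vorticity profile:
\begin{equation}\label{steady}
-\Delta\psi=F(\psi),\qquad F'\ge0 .
\end{equation}
Small perturbations of the vorticity are governed by the operator
\[
Lw=-\langle u,\nabla\rangle w-\langle\curl^{-1}w,\nabla\rangle\curl u .
\]
The main stability criterion is due to Kelvin \cite{K} and Arnold \cite{A}: the flow is stable if it is a nondegenerate maximum of the energy among isovortical flows; see also \cite{B,WG}. Kelvin expected saddles of the energy to be unstable. For Hamiltonian systems of finite dimension this converse fails even generically, because an equilibrium of even Morse index can be stabilized gyroscopically on an open set of parameters.

For the Euler equation, an odd index forces an unstable eigenvalue \cite{L1}. The index formula of Lin and Zeng \cite{LZ} shows that an even index may instead be absorbed by neutral modes. Beyond parity, instability has been proved for particular flows with symmetries, such as the Kolmogorov flow \cite{MS}, the cat's eyes \cite{LLZ} and, with computer assistance, Taylor--Green vortices \cite{CCDV}. For the passage from an unstable eigenvalue to nonlinear instability see \cite{L2}.

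Our starting point is the work of Shvydkoy and Latushkin \cite{SL}. They traced the nonzero Lyapunov exponents of $u$ to hyperbolic stagnation points, and proved that the essential spectrum of $L$ on $L_2$ is the whole imaginary axis when $u$ has arbitrarily long orbits. The neutral modes that absorb the index are then embedded in a continuum whose energy has the opposite sign. Such eigenvalues are known to leave the axis under suitable abstract perturbations, or if a Fermi golden rule is assumed \cite{G,CPV,LZ}. The physical mechanism is the pumping of a wave at its critical layer \cite{SM}.

The difficulty is to produce this coupling within the class of steady Euler flows on a fixed domain. Only a function of one variable can be varied, and it changes the whole flow nonlocally. Moreover, the coupling can vanish identically. For a vortex pair rotating in the plane, translations give a nonzero eigenvalue that survives every change of the profile.

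In this paper we show that translations are the only obstruction. We obtain a criterion that is necessary and sufficient for spectral stability on an open dense set of profiles near any nondegenerate flow \eqref{steady}. No symmetry, parity or golden rule is assumed. Resonant orbits accumulating at a separatrix have been used against embedded eigenvalues for the Vlasov--Poisson system \cite{HM}. Here we use them to read off the Taylor series of a neutral mode at the stagnation point.

\section{Notation and Preliminaries}\label{secnp}

We write $\nabla^\perp=(\partial_2,-\partial_1)$, $\{a,b\}=\langle\nabla^\perp a,\nabla b\rangle$, $X=\{\psi,\cdot\}$, $\omega=-\Delta\psi$ and $g=F'(\psi)$. The flow of $u$ is $\Phi_t$, and $G$ is the inverse of $-\Delta$ on functions of zero mean. Thus $Lw=-Xw+gXGw$. We call the flow {\em unstable} if $L$ has an eigenvalue with positive real part on the zero-mean subspace of $L_2$, and {\em stable} otherwise.

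A function $\psi$ is {\em simple} if it is a Morse function with distinct critical values. The components of its level sets are then centres, closed streamlines and separatrices. A separatrix consists of one saddle and two homoclinic loops. These components are the points of a connected graph with one cycle, the Reeb graph. In particular, saddles exist, and some closed streamline $\gamma_0$ is not contractible.

The period $T$ of the closed streamlines extends smoothly to the centres, since in Morse coordinates $X$ is a smooth nonvanishing multiple of the rotation field. A closed streamline is {\em twisting} if $dT/d\psi\ne0$ on it.

Let $\Pi$ be the time average along streamlines. Let $\ell$ be a nonzero real linear function with zero increment along $\gamma_0$, regarded as single valued on $\T^2\setminus\gamma_0$. Then $f_0=X\ell$ is a directional derivative of $\psi$, so $G(gf_0)=f_0\neq0$. Put
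\[
Y=\Big\{f\in L_2(g\,dx):\ \Pi f=0,\ \int gf\ell\,dx=0\Big\},
\]
and for $f\in Y$ put
\[
\phi=G(gf),\qquad \cL f=-X(f-\phi),\qquad Q(f)=\int g|f|^2-|\nabla\phi|^2\,dx .
\]
Here $gf$ is an isovortical perturbation that preserves the momentum, and $L(gf)=g\cL f$. Up to a negative factor, $Q$ is Arnold's second variation of the energy. The {\em index} $\kappa$ is the number of negative squares of $Q$ on $Y$. It is finite, because $Q$ is the identity minus a compact form. {\em Arnold's condition} is $\kappa=0$, with kernel $\C f_0$.

We have $f_0\in Y$, $\cL f_0=0$ and $Q(\cdot,f_0)=0$. Also $\int g(\cL f)\ell=Q(f,f_0)=0$. Since $X$ is skew-adjoint, $\cL$ generates a group on $Y$ that preserves $Q$. A vector $f$ lies in the kernel of $Q$ if and only if $f-\phi\in\ker X+\C\ell$, that is, if and only if $\cL f\in\C f_0$.

A {\em nonpositive mode} is a pair $(\lambda,f)$ such that
\[
f\in Y\setminus\C f_0,\qquad Q(f)\le0,\qquad \cL f-\lambda f\in\C f_0 .
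\]
If $\lambda\ne0$, adding a multiple of $f_0$ makes $f$ an eigenvector. An eigenfunction $w$ of $L$ with $\re\lambda>0$ equals $gf$, where $f=(\lambda+X)^{-1}XGw\in Y$ and $Q(f)=0$. So it gives a nonpositive mode.

We shall use three classical results.

{\em Pontryagin's theorem} \cite{P}. Suppose a strongly continuous group on a Hilbert space preserves a nondegenerate Hermitian form $Q$, equal to the identity minus a compact form and having a negative direction. Then its generator has an eigenvector $f$ with $Q(f)\le0$ and with eigenvalue in $\re\lambda\ge0$.

{\em The normal form at a saddle} \cite{M}. If $\psi$ is analytic near a saddle, there are analytic coordinates $p,q$ in which $\psi$ is a function of $pq$ and
\[
X=\Lambda(pq)(p\partial_p-q\partial_q),\qquad\Lambda(0)>0 .
\]
The numbers $\pm\Lambda(0)$ are the Lyapunov exponents of the saddle.

{\em Carleman's estimate} \cite[Ch.~VIII]{H}. Let $v$ be smooth and supported in a fixed compact set where $\nabla\psi\ne0$. Let $\vartheta=e^{\pm M\psi}$ with $M$ large. Then, for large $\tau$,
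\begin{equation}\label{carl}
\tau^{3/2}\|e^{\tau\vartheta}v\|_{L_2}+\tau^{1/2}\|e^{\tau\vartheta}\nabla v\|_{L_2}\lesssim\|e^{\tau\vartheta}\Delta v\|_{L_2}.
\end{equation}

\section{Main Results}\label{mres}

Fix a smooth profile $F_0$ and a simple solution $\psi_0$ of \eqref{steady}. Profiles are considered on a compact interval $J_0$ containing the range of $\psi_0$ in its interior. Fix $K>\max F_0'$, and an open set $S\subset\R$ that contains $\supp F_0'$ and the saddle values of $\psi_0$. The choice $S=\R$ is always allowed. Let
\[
\cP=\{F\in C^\infty(J_0):\ 0\le F'<K,\ F'=0\text{ outside }S\},
\]
with the topology of $W^{1,1}$. On $\cP$ this is also the topology of $W^{1,p}$ for every $p<\infty$.

The set $\Theta$ of {\em thresholds} consists of $0$ and the numbers $2\pi m/T(\gamma)$, where $m\in\mathbb Z$ and $\gamma$ is a centre or a non-twisting closed streamline with $\psi(\gamma)\in\overline S$. We make two nondegeneracy assumptions on $(F_0,\psi_0)$.
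\begin{itemize}
\item[(H1)] The kernel of $\Delta+g$ is spanned by $\partial_1\psi_0$ and $\partial_2\psi_0$.
\item[(H2)] No nonpositive mode has $\lambda\in i\Theta$.
\end{itemize}
By (H1), the nearby steady flows are parametrized by their profiles. The following proposition is proved in the Appendix.

\begin{PROP}\label{family}
There is a neighborhood $\cN$ of $F_0$ in $\cP$ such that for $F\in\cN$ equation \eqref{steady} has a unique solution $\psi_F$ near $\psi_0$ with $\int(\psi_F-\psi_0)\nabla\psi_0=0$. It is smooth and simple, and its saddle values lie in $S$. For every $p<\infty$, $\psi_F\in W^{3,p}$ and $g\in L_p$ depend continuously on $F$. Moreover:
\begin{itemize}
\item[(i)] $\|\psi_F-\psi_{\tilde F}\|_{C^1}\lesssim\|(F-\tilde F)(\psi_F)\|_{L_3}$.
\item[(ii)] Along finite-dimensional families of profiles, $\psi_F\in C^\infty$ depends smoothly on $F$. Its derivative $\dot\psi$ in a direction $h$ satisfies $-(\Delta+g)\dot\psi=h(\psi)$ and $\int\dot\psi\nabla\psi_0=0$. For all $v$,
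\[
\|v\|_{H^{s+2}}\lesssim\|(\Delta+g)v\|_{H^s}+\Big|\int v\nabla\psi_0\Big| .
\]
\item[(iii)] If $F_j\to F$, $\nu_j\in\Theta(F_j)$ and $\nu_j\to\nu$, then $\nu\in\Theta(F)$.
\end{itemize}
\end{PROP}

We call a profile stable or unstable if its flow is.

\begin{THEOREM}\label{T1}
Assume {\rm(H1)} and {\rm(H2)}, and let $\kappa$ be the index of $\psi_0$. If $\cN$ is small enough, the following holds.
\begin{itemize}
\item[\bf(a)] If $\kappa=0$, every $F\in\cN$ is stable.
\item[\bf(b)] If $\kappa>0$, the unstable profiles form an open and dense subset of $\cN$.
\end{itemize}
\end{THEOREM}

\begin{THEOREM}\label{T2}
In case {\bf(b)}, suppose that $F_0$ is constant near each saddle value of $\psi_0$. Then $F_0$ is a limit in $C^\infty$ of unstable profiles from $\cP$.
\end{THEOREM}

\begin{COROL}
Under {\rm(H1)} and {\rm(H2)}, Arnold's condition holds if and only if all profiles in some neighborhood of $F_0$ in $\cP$ are stable. If it fails, there are smooth unstable steady flows with monotone profiles whose vorticities converge to that of $\psi_0$ in $W^{1,p}$ for every $p<\infty$.
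\end{COROL}

\begin{REMARK}
At $\lambda=0$, (H2) says that the kernel of $Q$ is $\C f_0$. This is all that (H2) requires if $\overline S$ contains no centre value and the closed streamlines with levels in $\overline S$ are twisting. In general, eigenvectors with different imaginary eigenvalues are $Q$-orthogonal. So the rest of (H2) asks that at most $\kappa$ numbers avoid $\Theta$, which is a closed set of measure zero by Sard's theorem.

We do not prove that (H1) and (H2) are generic. We also do not prove density in $C^\infty$ without the extra assumption of Theorem~\ref{T2}, and we do not exclude a nowhere dense set of stable profiles in case (b).\hfill$\Diamond$
\end{REMARK}

The plan for (b) is as follows. If all nearby profiles were stable, each would have a neutral mode that does not couple to any resonant streamline. We call such modes silent. A small step in the vorticity near a resonant streamline produces a coupling whose singular part is local and explicit. Near a saddle this part cannot vanish on all resonant streamlines (Proposition~\ref{rigid}). This gives arbitrarily many independent conditions on the profile (Proposition~\ref{detect}), and a count of dimensions ends the proof.

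\section{Proofs}\label{prfs}

We begin with the compactness of nonpositive modes. Adding a multiple of $f_0$ and rescaling, we can normalize such a mode by $\|\nabla\phi\|_{L_2}=1$ and $\nabla\phi\perp\nabla f_0$.

\begin{LEMMA}\label{comp}
Let $F_j\to F$ in $\cN$, and let $(\lambda_j,f_j)$ be normalized nonpositive modes for $F_j$. Along a subsequence, $\lambda_j\to\lambda$ and $\phi_j\to\phi$ uniformly and in $H^1$, where $\phi$ comes from a nonpositive mode $(\lambda,f)$ for $F$. The same holds for eigenvectors with $Q(f_j)\le0$, $\|\nabla\phi_j\|_{L_2}=1$ and $\inf|\lambda_j|>0$, and then the limit is an eigenvector.
\end{LEMMA}

\begin{proof}
We have $\int g_j|f_j|^2\le1$. Pairing the equation $\cL f_j-\lambda_jf_j=a_jf_0$ with $g_j\bar\phi_j$ bounds $\lambda_j$, and pairing it with $g_jf_0$ bounds $a_j$. Pass to a weak limit of $g_j^{1/2}f_j$ in $L_2$. Then $w_j=g_jf_j$ converges weakly to $gf$, with $\int g|f|^2\le1$. Hence $\phi_j\to\phi=G(gf)$ uniformly and in $H^1$. So the normalization is preserved and $Q(f)\le0$.

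The equation for $w_j$ passes to the limit in distributions. The conditions defining $Y$ say that $w_j$ is orthogonal to $\ell$ and to the functions of $\psi_j$ supported inside an edge of the Reeb graph. They also pass to the limit, because $\psi_j\to\psi$ in $C^2$ and $\psi$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(a), and of openness in (b)]
If unstable profiles converge to $F_0$, Lemma~\ref{comp} gives a nonpositive mode for $F_0$. If $\kappa=0$, this mode lies in the kernel of $Q$, which contradicts (H2).

A number $\lambda$ with $\re\lambda>0$ is an eigenvalue if and only if $1$ is an eigenvalue of the compact operator
\[
\phi\mapsto G\big(gX(\lambda+X)^{-1}\phi\big)=G\big(g\phi-\lambda g(\lambda+X)^{-1}\phi\big)
\]
on $H^1$; compare \cite{L1,LV}. This operator is analytic in $\lambda$ and small for large $\re\lambda$. It is norm continuous in $F$, since the resolvent of $X$ is strongly continuous in $F$ and $H^1\subset L_2$ is compact. By the operator Rouch\'e theorem \cite{GS}, instability is an open property.
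\end{proof}

From now on $\kappa>0$.

\begin{LEMMA}\label{freq}
If $\cN$ is small, there is a compact set $I\subset(0,\infty)$ that contains no threshold of any $F\in\cN$ and has the following property. Every stable $F\in\cN$ has an eigenvector $\cL f=i\nu f$ with $\nu\in I$ and $Q(f)\le0$.
\end{LEMMA}

\begin{proof}
Choose a continuous function whose orthogonal projection to $Y$ has $Q<0$ for $F_0$. The averages $\Pi$ of this function and of $\ell$ converge boundedly almost everywhere as $F\to F_0$. Also $\int g|\ell-\Pi\ell|^2>0$, since $gX\ell\neq0$. Hence $Q$ has a negative direction for all $F$ near $F_0$.

If the kernel of $Q$ is larger than $\C f_0$, it contains a nonpositive mode with $\lambda=0$. Otherwise we apply Pontryagin's theorem on $Y/\C f_0$. In either case a stable $F$ has a nonpositive mode with $\lambda=i\nu$, and complex conjugation makes $\nu\ge0$.

By Lemma~\ref{comp} and (H2), the set of such $\nu$ for $F_0$ is compact and disjoint from $\Theta(F_0)$. Take for $I$ a small closed neighborhood of it, and apply Lemma~\ref{comp} and Proposition~\ref{family}(iii).
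\end{proof}

\subsection*{Silent modes}
Call $F\in\cN$ {\em flat} if $\supp F'$ is a compact subset of $S$ that contains no saddle value of $\psi_F$. Let $U$ be the set of points where $\psi$ lies in $S$ and is not a saddle value.

For $\nu\in I$, a closed streamline $\gamma$ is {\em resonant} if $e^{i\nu T(\gamma)}=1$. We then fix $x\in\gamma$ and put
\[
M_\gamma(v)=\int_0^{T(\gamma)}e^{i\nu t}v(\Phi_tx)\,dt .
\]
On every closed streamline, a solution of $(i\nu+X)\chi=v$ satisfies
\begin{equation}\label{cohom}
(e^{i\nu T(x)}-1)\chi(x)=\int_0^{T(x)}e^{i\nu t}v(\Phi_tx)\,dt .
\end{equation}
Since $\nu\notin\Theta$, the first factor has only simple zeros in $U$, and these are the resonant streamlines. Suppose $v\in H^{s+1}$ and $M_\gamma(v)=0$ on all of them. By Hardy's inequality, \eqref{cohom} then defines a solution $\chi\in H^s_{loc}(U)$, and
\begin{equation}\label{hardy}
\|\chi\|_{H^s(\psi\in J)}\lesssim\|(i\nu+X)\chi\|_{H^{s+1}(\psi\in J')},\qquad s\ge0 .
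\end{equation}
Here $J\subset\operatorname{int}J'$ are compact subsets of $S$ without saddle values. The constant is uniform in $\nu\in I$ and under $C^\infty$-small changes of $\psi$.

A {\em silent mode} of a flat profile is a pair $(\nu,\phi)$ that comes from an eigenvector as in Lemma~\ref{freq} and satisfies $\|\nabla\phi\|_{L_2}=1$ and $M_\gamma(\phi)=0$ for every resonant $\gamma\subset U$. Where $g>0$, the function $\chi=(\phi-f)/(i\nu)$ satisfies $X\chi=f$ and $(i\nu+X)\chi=\phi$. Hence the solution $\chi$ given by \eqref{cohom} for $v=\phi$ satisfies
\begin{equation}\label{mode}
(i\nu+X)\chi=\phi\ \text{ in }U,\qquad -\Delta\phi=g(\phi-i\nu\chi)=\{\omega,\chi\}\ \text{ on }\T^2 .
\end{equation}

Fix a flat $F$. Call a smooth function $h$ {\em admissible} if $\supp h'$ is a compact subset of $S$ without saddle values of $\psi_F$.

\begin{LEMMA}\label{silent}
Let $h$ be small and range over a finite-dimensional space of admissible functions, with $F+h\in\cN$. The silent modes of the profiles $F+h$ are bounded in $C^\infty(\T^2)$, and the functions $\chi$ are bounded in $C^\infty_{loc}(U)$. Limits of silent modes are silent. If all profiles in $\cN$ that are $C^\infty$-close to $F$ are stable, then each $F+h$ has a silent mode.
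\end{LEMMA}

\begin{proof}
By \eqref{hardy} and \eqref{mode}, a bound for $\phi$ in $H^s$ gives a bound in $H^{s+1}$, starting from $s=2$. A resonant streamline in $U$ is twisting, so it persists under small changes of $\psi$ and $\nu$. The conditions $M_\gamma(\phi)=0$ therefore pass to the limit in Lemma~\ref{comp}.

Choose a smooth $h_*$ with $h_*'>0$ on $S$ and $h_*'=0$ elsewhere. Apply Lemma~\ref{freq} to $F+h+\varepsilon h_*$. Now $g>0$ on $U$, so $\chi=(\phi-f)/(i\nu)$ is locally square integrable there. If $M_\gamma(\phi)\ne0$, then \eqref{cohom} and the continuity of $\phi$ would give $|\chi|\gtrsim|\psi-\psi(\gamma)|^{-1}$ near $\gamma$. So $M_\gamma(\phi)=0$. Let $\varepsilon\to0$.
\end{proof}

\subsection*{The response to a step in the vorticity}
Fix a silent mode of $F$ and a separatrix $\Gamma$. Near the level of $\Gamma$ the vorticity is constant. So $\psi$ is analytic there, $\phi$ is harmonic, and, by \eqref{cohom}, $\chi$ is analytic off that level.

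We regard $z=x_1+ix_2$ and $\zeta=\bar z$ as independent variables. Then $\Delta=4\partial_z\partial_\zeta$ and $\{a,b\}=2i(a_zb_\zeta-a_\zeta b_z)$. Let $\gamma$ be a resonant streamline near $\Gamma$, and let $c$ be close to $\psi(\gamma)$. Near the whole level set of $\gamma$, define the Schwarz functions $\zeta_c(z)$ and $z_c(\zeta)$ by
\[
\psi(z,\zeta_c)=c=\psi(z_c,\zeta).
\]
Define $\Psi_c$, equal to zero on $\{\psi=c\}$, and $\phi_c$ by
\[
4\partial_z\Psi_c=\zeta_c-\zeta,\qquad4\partial_\zeta\Psi_c=z_c-z,\qquad
\phi_c=\tfrac i2\big(\chi(z,\zeta_c)-\chi(z_c,\zeta)\big).
\]
Then $-\Delta\Psi_c=1$ and $\Delta\phi_c=0$. On $\{\psi=c\}$ we have $\nabla\Psi_c=0$, $\phi_c=0$ and $\langle\nabla\phi_c,\nabla\psi\rangle=-X\chi$. Hence
\begin{equation}\label{step}
-\Delta(\mathbf 1_{\psi>c}\Psi_c)=\mathbf 1_{\psi>c},\qquad
-\Delta(\mathbf 1_{\psi>c}\phi_c)=\{\mathbf 1_{\psi>c},\chi\}.
\end{equation}
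The local part of the coupling is the analytic function
\[
m_\gamma(c)=M_\gamma\big(\phi_c-\{\Psi_c,\chi\}\big)=\tfrac i2M_\gamma(R_c^+-R_c^-),
\]
where
\begin{equation}\label{Rc}
\begin{split}
R_c^+&=\chi(z,\zeta_c)-\chi(z,\zeta)-(\zeta_c-\zeta)\chi_\zeta(z,\zeta),\\
R_c^-&=\chi(z_c,\zeta)-\chi(z,\zeta)-(z_c-z)\chi_z(z,\zeta).
\end{split}
\end{equation}
Write $R_c^\pm=\sum_{j\ge2}E_j^\pm(c-\psi)^j$. Then $j!\,E_j^+=\partial^j\chi-\chi_\zeta\,\partial^j\zeta$ with $\partial=\psi_\zeta^{-1}\partial_\zeta$, and $E_j^-$ is obtained by exchanging $z$ and $\zeta$. These expressions are linear in $\chi$ and vanish for affine $\chi$. Their poles lie on $\psi_\zeta=0$ and on $\psi_z=0$, respectively.

\begin{PROP}\label{rigid}
For every silent mode there are resonant streamlines $\gamma$ arbitrarily close to $\Gamma$ with $m_\gamma\not\equiv0$.
\end{PROP}

The proof uses the following lemma about the linear flow, proved in the Appendix.

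\begin{LEMMA}\label{poly}
Let $p,q$ be linear coordinates on $\R^2$, let $\psi=pq$ and $A=p\partial_p-q\partial_q$, and let $\alpha>0$. Let $\chi$ be a homogeneous polynomial of degree $d\ge2$ such that $(i\alpha+A)\chi$ is harmonic. For signs $\epsilon_1,\epsilon_2$, let $k^j_{\epsilon_1\epsilon_2}$ be the sum of the residues of
\[
e^{i\alpha s}(E_j^+-E_j^-)(\epsilon_1e^s,\epsilon_2e^{-s})
\]
in the strip $0<\im s<2\pi$. If $k^j_{++}=k^j_{+-}=0$ for all $j\ge2$, then $\chi=0$.
\end{LEMMA}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Assume that $m_\gamma\equiv0$ for all resonant $\gamma$ near $\Gamma$. Take normal coordinates $p,q$ at the saddle, and label streamlines by $c=pq$. We may assume that one loop leaves along $p>0$ and returns along $q>0$. The other loop then uses the negative half-axes. For $c>0$ there are two families of closed streamlines, each following one loop. For $c<0$ there is one family, which follows both. In each family $T\to\infty$ as $c\to0$, so there is a streamline with $\nu T=2\pi m$ for every large integer $m$.

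{\em Step 1: $\chi$ is analytic near $\Gamma$.} Expand $\phi$ in terms $a_n(pq)p^n$ and $a_{-n}(pq)q^n$. Divide them by $i\nu+n\Lambda(pq)$ and $i\nu-n\Lambda(pq)$, respectively. As $\nu\ne0$, this gives an analytic solution of $(i\nu+X)\chi=\phi$ near the saddle.

Continue this solution along one loop by solving the equation. On its return, it differs from the original solution, on a transversal, by an analytic function of $c$. On a resonant streamline that follows only this loop, every solution is periodic, because $M_\gamma(\phi)=0$. So the difference has zeros accumulating at $c=0$, and it vanishes identically. We obtain an analytic solution near $\Gamma$. It coincides with $\chi$ on the nonresonant streamlines, and hence everywhere.

{\em Step 2: $\chi$ is affine near the saddle.} Otherwise, write $\chi=\chi_1+\chi_d+\dots$ in the Euclidean coordinates, with $\chi_1$ affine and $\chi_d\ne0$ homogeneous of degree $d\ge2$. The function $X\chi_1$ is harmonic, because $\Delta\psi$ is constant. Hence $(i\nu+X)(\chi-\chi_1)$ is harmonic, and so is its lowest order term $\Lambda(0)(i\alpha+A)\chi_d$. Here $\alpha=\nu/\Lambda(0)$.

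Fix $j$ and put $E=E_j^+-E_j^-$. By our assumption, $M_\gamma(E)=0$. A streamline crosses the square $|p|,|q|\le\delta$ along
\[
p=\epsilon_1|c|^{1/2}e^{\Lambda t},\qquad q=\epsilon_2|c|^{1/2}e^{-\Lambda t},\qquad|t|\le\tau=\Lambda^{-1}\log(\delta|c|^{-1/2}),
\]
where $\Lambda=\Lambda(c)$. On this curve $E$ is meromorphic in $t$ and has period $2\pi i/\Lambda$, while this shift multiplies $e^{i\nu t}$ by $e^{-2\pi\nu/\Lambda}\ne1$. Apply the residue theorem to the rectangle of that height.

The vertical sides lie on $|p|=\delta$ and $|q|=\delta$, where $E$ is analytic. The poles have $|p|\asymp|q|\asymp|c|^{1/2}$. On this scale $|c|^{j-d/2}E$ converges to a nonzero multiple of the same expression for $pq$ and $\chi_d$. Therefore
\[
\int_{-\tau}^\tau e^{i\nu t}E\,dt=e^{i\nu\tau}a_1(c)+e^{-i\nu\tau}a_2(c)+|c|^{d/2-j}\big(Ck^j_{\epsilon_1\epsilon_2}+o(1)\big),
\]
where $C\neq0$ and $a_1,a_2$ are analytic at $c=0$. Outside the square, the times $T_1,T_2$ spent along the two loops, and the integrals of $e^{i\nu t}E$ along them, are analytic at $c=0$.

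Measure time from an exit from the square. For the family in the quadrant $p,q>0$ we have $T=T_1+2\tau$. When $\nu T=2\pi m$, we get
\[
0=M_\gamma(E)=a(c)+(-1)^m|c|^{d/2-j}\big(C_1k^j_{++}+o(1)\big),
\]
with $a$ analytic and $C_1\neq0$. The function $|c|^{j-d/2}a(c)$ has a one-sided limit in $\C\cup\{\infty\}$ at $c=0$, whereas $(-1)^m$ alternates. Hence $k^j_{++}=0$.

For the family with $c<0$ we have $T=T_1+T_2+4\tau$. So $e^{i\nu\tau}=i^me^{-i\nu(T_1+T_2)/4}$ on the resonant streamlines, and
\[
0=a(c)+(-1)^m\tilde a(c)+|c|^{d/2-j}\big(i^mC_2k^j_{-+}+i^{-m}C_3k^j_{+-}+o(1)\big),
\]
with $a,\tilde a$ analytic and $C_2,C_3\ne0$. Apply the previous argument to even $m$ and to odd $m$ separately. It gives $C_2k^j_{-+}\pm C_3k^j_{+-}=0$, so $k^j_{+-}=0$. Lemma~\ref{poly} now gives $\chi_d=0$, a contradiction.

{\em Step 3: continuation to the torus.} Let $b\in\C^2$ be the gradient of $\chi$ near the saddle. The smooth field
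\[
W=\nabla\phi-i\nu b-\nabla\langle u,b\rangle
\]
vanishes near the saddle. It is harmonic wherever $\psi\notin\supp F'$, so it vanishes near $\Gamma$. Consider the set of components of level sets near which $W=0$. It is open in the Reeb graph, and we claim that it is closed. At levels outside $\supp F'$ this follows from analyticity, and at a centre from continuity.

It remains to consider a closed streamline $\gamma\subset U$ with $W=0$ on one side of it. Integrating $W$ along $\gamma$ shows that $\chi_1=\langle b,x\rangle+\mathrm{const}$ is single valued near $\gamma$. Choose the constant so that $\tilde\phi=\phi-(i\nu+X)\chi_1$ vanishes on that side. Then $\tilde\chi=\chi-\chi_1$ vanishes there too. Since $-\Delta X\chi_1=gX\chi_1$, we have
\[
(i\nu+X)\tilde\chi=\tilde\phi,\qquad-\Delta\tilde\phi=g(\tilde\phi-i\nu\tilde\chi).
\]
Let $\eta(\psi)$ be a cutoff equal to $1$ near $\gamma$, and put $v=\eta\tilde\phi$. Functions of $\psi$ commute with $X$, so \eqref{hardy} gives
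\[
\|e^{\tau\vartheta}\eta\tilde\chi\|_{L_2}\lesssim\tau\|e^{\tau\vartheta}v\|_{L_2}+\|e^{\tau\vartheta}\nabla v\|_{L_2}.
\]
This is absorbed by the left side of \eqref{carl}, leaving only terms supported where $\nabla\eta\neq0$. Choose $\vartheta$ decreasing towards the other side of $\gamma$, and let $\tau\to\infty$. We conclude that $\tilde\phi=0$ near $\gamma$, which proves the claim.

Thus $W=0$ on $\T^2$. Its mean value is $-i\nu b$, so $b=0$ and $\nabla\phi=0$. This contradicts the normalization.
\end{proof}

\subsection*{Variation of the profile}
Let $P_n$ be the projection onto the Fourier modes with $|\mathbf k|\le n$. Fix $J\supset\supp F'$ and $J'$ as in \eqref{hardy}. Suppose that smooth functions satisfy $(i\nu+X)\dot\chi=v+r_1$ on $\{\psi\in J'\}$ and $-\Delta v=gX\dot\chi+r_2$ on $\T^2$. Then \eqref{hardy} gives
\[
\|v\|_{H^2}\lesssim\|v\|_{H^1}+\|r_1\|_{H^1}+\|r_2\|_{L_2}.
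\]
So we can fix $n$, depending only on $F$ and $I$, such that
\begin{equation}\label{apriori}
\|v\|_{H^2}\lesssim\|P_nv\|_{L_2}+\|r_1\|_{H^1(\psi\in J')}+\|r_2\|_{L_2}.
\end{equation}

For an admissible $h$, let $\dot\psi$ be as in Proposition~\ref{family}(ii), and let $\dot\omega=g\dot\psi+h(\psi)$. Consider the linearization of \eqref{mode} at fixed $\nu$ and fixed $P_n\phi$:
\begin{equation}\label{lin}
(i\nu+X)\dot\chi=\dot\phi-\{\dot\psi,\chi\},\qquad-\Delta\dot\phi=gX\dot\chi+\{\dot\omega,\chi\},\qquad P_n\dot\phi=0 .
\end{equation}
The unknowns are $\dot\phi\in C^\infty(\T^2)$ and $\dot\chi\in C^\infty(U)$. A real space $\cH$ of admissible functions {\em detects} the silent mode if \eqref{lin} with $h\in\cH$ implies $h=0$ and $\dot\phi=0$.

\begin{PROP}\label{detect}
For every $N$, every silent mode of $F$ is detected by a space of dimension $N$.
\end{PROP}

\begin{proof}
By Proposition~\ref{rigid}, there are resonant streamlines $\gamma_1,\dots,\gamma_N$ near $\Gamma$, on distinct levels $c_i\notin J'$, such that
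\[
m_{\gamma_i}(c)=\mu_i(c-c_i)^{j_i}+\dots,\qquad\mu_i\neq0 .
\]
Choose real $k_i\in C_0^\infty(\R)$ with $\int k_i(s)s^l\,ds=0$ for $0\le l\le j_i$, and with $\int_{-\infty}^0k_i(s)s^{j_i}\,ds=1$. For small $\rho$, define compactly supported functions $h_i$ by
\[
h_i'(c)=\rho^{-j_i-1}k_i\big((c-c_i)/\rho\big).
\]
Then $\int h_i'(c)a(c)\,dc=O(\rho)$ for every smooth $a$.

Take fixed cutoffs $\eta_i$, equal to $1$ near $\{\psi=c_i\}$, with small disjoint supports that avoid $\{\psi\in J'\}$. Put
\[
\psi_i=\eta_i\int_{c<\psi}h_i'(c)\Psi_c\,dc,\qquad\phi_i=\eta_i\int_{c<\psi}h_i'(c)\phi_c\,dc .
\]
Where $\nabla\eta_i\ne0$, these integrals are either zero or extend over all of $\supp h_i'$. So \eqref{step} gives
\[
-\Delta\psi_i=h_i(\psi)+O(\rho),\qquad-\Delta\phi_i=\{h_i(\psi),\chi\}+O(\rho)
\]
in every $C^k$. The integrals of $\psi_i$ and $\phi_i$ against fixed smooth functions are also $O(\rho)$, by Fubini's theorem.

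Suppose that \eqref{lin} holds with $h=\sum t_ih_i$ and $|t|=1$. Since $g\psi_i=0$, Proposition~\ref{family}(ii) gives $\dot\psi=\sum t_i\psi_i+O(\rho)$ in every $C^k$. Apply \eqref{apriori} to $v=\dot\phi-\sum t_i\phi_i$. All three terms on the right are $O(\rho)$, so $v=O(\rho)$ uniformly. The first equation in \eqref{lin} now gives
\[
0=M_{\gamma_i}\big(\dot\phi-\{\dot\psi,\chi\}\big)=t_i\int_{c<c_i}h_i'(c)m_{\gamma_i}(c)\,dc+O(\rho)=t_i\mu_i+O(\rho)
\]
for each $i$. This is impossible for small $\rho$. Hence $h=0$, and then $\dot\phi=0$ by \eqref{apriori}.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{T1}(b) and \ref{T2}]
We first show that every flat $F\in\cN$ is a limit in $C^\infty$ of unstable profiles from $\cN$. This contains Theorem~\ref{T2}. Assume the contrary, and put $N=2+2\operatorname{rank}P_n$.

By Lemma~\ref{silent}, the silent modes of $F$ form a compact set. Detection by a given finite-dimensional space is an open condition on this set. Indeed, by \eqref{hardy} and elliptic regularity, solutions of \eqref{lin} with $|h|+\|\dot\phi\|_{H^2}=1$ are bounded in $C^\infty$, and so they have nonzero limits. Hence there are finitely many spaces $\cH_1,\dots,\cH_r$ of dimension $N$ such that each silent mode of $F$ is detected by one of them.

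Let $\cH$ be their sum. Choose an admissible $h_0$ with $h_0'\ge0$ everywhere and $h_0'>0$ on the supports of the derivatives of all elements of $\cH$. We consider the profiles $F+h$ with small $h\in\cH+\R h_0$.

Suppose that $\cH_i$ detects $(\nu_*,\phi_*)$. We claim that any two silent modes $(\nu,\phi)$ of $F+h$ and $(\tilde\nu,\tilde\phi)$ of $F+\tilde h$ satisfy
\begin{equation}\label{lip}
|h-\tilde h|\lesssim|\nu-\tilde\nu|+\|P_n(\phi-\tilde\phi)\|_{L_2},
\end{equation}
provided that $h-\tilde h\in\cH_i$ and both triples are close to $(0,\nu_*,\phi_*)$.

If the claim fails, there are sequences converging to this triple for which the right side of \eqref{lip} is $o(R)$, where $R=|h-\tilde h|+\|\phi-\tilde\phi\|_{H^2}>0$. Subtract the two copies of \eqref{mode}. By Lemma~\ref{silent} and \eqref{hardy},
\[
\|\chi-\tilde\chi\|_{H^s_{loc}(U)}+\|\phi-\tilde\phi\|_{H^{s+2}}\lesssim\|\phi-\tilde\phi\|_{H^{s+1}}+R,\qquad s\ge0 .
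\]
So the differences divided by $R$ are bounded in $C^\infty$. A subsequence converges to a nonzero solution of \eqref{lin} with direction in $\cH_i$. This contradiction proves \eqref{lip}.

Cover the silent modes of $F$ by finitely many neighborhoods on whose closures \eqref{lip} holds. Fix a small $\varepsilon>0$. Let $B$ be a closed ball in $\varepsilon h_0+\cH$, centred at $\varepsilon h_0$, and so small that $F+h\in\cN$ for $h\in B$. By Lemma~\ref{silent}, for every $h\in B$ the profile $F+h$ has a silent mode, and this mode lies in one of the chosen neighborhoods.

The set of $h\in B$ having a silent mode in the closure of a given neighborhood is closed. By \eqref{lip}, each of its sections parallel to the corresponding $\cH_i$ is a Lipschitz image of a subset of $\R^{N-1}$. So it has measure zero by Fubini's theorem. Finitely many such sets cannot cover $B$, and we have a contradiction.

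It remains to show that flat profiles are dense in $\cN$. Given $F$, first multiply $F'$ by a cutoff, so that its support becomes a compact subset of $S$. Next, change $F'$ on an interval of length $O(\delta)$ around each saddle value, so that it vanishes within distance $\delta$ of that value. Since $\max F'<K$, this can be done keeping $0\le F'<K$ and keeping the integral of $F'$ over the interval.

The profile then changes by $O(\delta)$, and only on these intervals. The change of $F(\psi)$ is therefore $o(\delta)$ in $L_3$. By Proposition~\ref{family}(i), the saddle values move by $o(\delta)$. So the new profile is flat for small $\delta$.
\end{proof}

\section*{Appendixes}

\begin{proof}[{\bf 1.} Proof of Proposition~\ref{family}]
We solve $-\Delta\psi=F(\psi)+\langle b,\nabla\psi_0\rangle$ for $(\psi,b)\in W^{2,3}\times\R^2$, subject to the stated normalization. By (H1), the linearization at $(F_0,\psi_0,0)$ is invertible. The critical set of $\psi_0$ is finite and $0\le F'\le K$. Hence $F'(\psi)\to F_0'(\psi_0)$ in every $L_p$, $p<\infty$, as $F\to F_0$ in $\cP$ and $\psi\to\psi_0$ in $C^1$.

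The contraction principle now gives existence, uniqueness and (i). Multiplying the equation by $\nabla\psi$ and integrating gives $b=0$. The identity $-\nabla\Delta\psi=F'(\psi)\nabla\psi$ gives continuity in $W^{3,p}\subset C^2$, so $\psi_F$ is simple. Statement (ii) follows from the implicit function theorem and elliptic regularity.

For (iii) we use the formula
\[
\frac{dT}{d\psi}=\int_0^T\diver\Big(\frac{\nabla\psi}{|\nabla\psi|^2}\Big)\circ\Phi_t\,dt .
\]
Suppose that closed streamlines $\gamma_j$ of $\psi_{F_j}$ approach a separatrix, and that their levels are at distance $\delta_j$ from the saddle value of $\psi_{F_j}$. At distance $|x|$ from the saddle the integrand is $O(|x|^{-2})$. After a dilation by $\delta_j^{1/2}$, dominated convergence reduces the integral to the one for a quadratic $\psi$. Thus, along a subsequence, $\delta_j|dT/d\psi|$ tends to $1/\Lambda$ or $2/\Lambda$, where $\Lambda$ is the Lyapunov exponent of the saddle. In particular, $\gamma_j$ is twisting.

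Hence the streamlines and centres that define thresholds can accumulate only at closed streamlines or centres. There $T$ is continuous under $C^2$ convergence, and at closed streamlines so is $dT/d\psi$. This gives (iii).
\end{proof}

\begin{proof}[{\bf 2.} Proof of Lemma~\ref{poly}]
Replace $(p,q)$ by $(\beta p,q/\beta)$ with a suitable $\beta>0$, and exchange the labels $\pm$ if necessary. We may then assume that $\partial_\zeta$ and $\partial_z$ are proportional to $D_+$ and $D_-$, where
\[
D_\pm=e^{\pm i\theta}\partial_p+\partial_q,\qquad0<\theta<\pi .
\]
The function $E_j^\pm$ is homogeneous of degree $d-2j$, with poles on the line $p+e^{\pm i\theta}q=0$. Put $P_\pm=(ie^{\pm i\theta/2},-ie^{\mp i\theta/2})$. Let $\rho_\pm$ be the residue at $s=0$ of $e^{i\alpha s}E_j^\pm(e^{sA}P_\pm)$, where $e^{sA}(p,q)=(e^sp,e^{-s}q)$.

A shift of $s$ by $\pi i$ multiplies the residues by $\sigma=(-1)^de^{-\pi\alpha}\ne\pm1$. For the signs $++$, the poles with $0<\im s<\pi$ are $s=i(\pi\pm\theta)/2$. For the signs $+-$, they are $s=i\theta/2$ and $s=i(\pi-\theta/2)$. Hence, up to nonzero factors,
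\[
k^j_{++}=e^{-\alpha\theta/2}\rho_+-e^{\alpha\theta/2}\rho_-,\qquad
k^j_{+-}=e^{-\alpha\theta/2}\rho_+-\sigma e^{\alpha\theta/2}\rho_- .
\]
So $\rho_+=\rho_-=0$ for every $j$.

We next show that $D_+^d\chi=0$. Use complex coordinates $x,y$ in which a point is $yP_++xAP_+$, where $A(p,q)=(p,-q)$. Then $pq=y^2-x^2$, the field $\partial_x$ is proportional to $D_+$, and $e^{sA}P_+$ has coordinates $x=\sinh s$, $y=\cosh s$. By \eqref{Rc},
\[
R_c^+=\chi(x_c,y)-\chi(x,y)-(x_c-x)\chi_x(x,y),\qquad x_c=(y^2-c)^{1/2}.
\]
Since all $\rho_+$ vanish, the integral of $e^{i\alpha s}R_c^+$ over a small circle around $s=0$ is zero for $c$ near $1$.

For $c<1$, collapse the circle onto the cut $s=it$, $|t|\le t_c=\arccos\sqrt c$. With $\xi=(\cos^2t-c)^{1/2}$, we get
\[
\int_{-t_c}^{t_c}e^{-\alpha t}\big[\chi(\xi,\cos t)-\chi(-\xi,\cos t)-2\xi\chi_x(i\sin t,\cos t)\big]dt=0 .
\]
The substitution $\sin t=(1-c)^{1/2}\sin t'$ shows that the left side is analytic in $c\in(0,1)$. So it vanishes on this whole interval. Differentiation in $c$ gives
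\[
\int_{-t_c}^{t_c}e^{-\alpha t}\big[\chi_x(\xi,\cos t)+\chi_x(-\xi,\cos t)-2\chi_x(i\sin t,\cos t)\big]\frac{dt}\xi=0 .
\]
Since $d\ge2$, the bracket equals $-2\chi_x(\pm i,0)+O(\cos t)$ near $t=\pm\pi/2$. As $c\to0$, the coefficient of $\log c$ must vanish, so
\[
e^{-\alpha\pi/2}\chi_x(i,0)+e^{\alpha\pi/2}\chi_x(-i,0)=0 .
\]
But $\chi_x(-i,0)=(-1)^{d-1}\chi_x(i,0)$ and $\alpha\neq0$. Hence the coefficient of $x^d$ in $\chi$ is zero, that is, $D_+^d\chi=0$. In the same way, $D_-^d\chi=0$.

We return to the coordinates $p,q$, in which these two conditions read $\chi(e^{\pm i\theta},1)=0$. By harmonicity,
\[
(i\alpha+A)\chi=a(p-e^{-i\theta}q)^d+b(p-e^{i\theta}q)^d .
\]
The operator $i\alpha+A$ multiplies $p^lq^{d-l}$ by $i\alpha+2l-d$. For real $n$ we have
\[
\frac{e^{in\theta}}{i\alpha+n}=-ie^{\alpha\theta}\int_\theta^\infty e^{-\alpha t}e^{int}\,dt .
\]
With $H(\theta)=\int_\theta^\infty e^{-\alpha t}\sin^dt\,dt$, the binomial formula turns the two conditions into
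\[
ae^{\alpha\theta}H(\theta)+be^{id\theta}H(0)=0,\qquad ae^{-id\theta}H(0)+be^{-\alpha\theta}H(-\theta)=0 .
\]
It remains to see that $H(\theta)H(-\theta)\ne H(0)^2$.

Put $\epsilon=(-1)^d$ and $I_\pm(\theta)=\int_0^\theta e^{\mp\alpha t}\sin^dt\,dt$. Then $H(\theta)=H(0)-I_+$ and $H(-\theta)=H(0)+\epsilon I_-$. Also
\[
H(0)=\frac{I_+(\pi)}{1-\epsilon e^{-\pi\alpha}}>0,\qquad I_-(\pi)=e^{\pi\alpha}I_+(\pi).
\]
With $r=1/I_+-\epsilon/I_-$, these identities give
\[
H(\theta)H(-\theta)-H(0)^2=\epsilon I_+I_-H(0)\big(r(\theta)-r(\pi)\big).
\]
Finally,
\[
r'=-\sin^d\theta\,\big(e^{-\alpha\theta}I_+^{-2}-\epsilon e^{\alpha\theta}I_-^{-2}\big)<0\quad\text{on }(0,\pi),
\]
because
\[
I_--e^{\alpha\theta}I_+=\int_{\theta/2}^\theta\big(e^{\alpha t}-e^{\alpha(\theta-t)}\big)\big(\sin^dt-\sin^d(\theta-t)\big)dt>0 .
\]
So $r(\theta)\ne r(\pi)$. Hence $a=b=0$, and $\chi=0$.
\end{proof}

\begin{thebibliography}{CCDV}

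\bibitem[A]{A} V.~I. Arnold, {\em On an a priori estimate in the theory of hydrodynamical stability}, Amer. Math. Soc. Transl. (2) {\bf 79} (1969), 267--269.

\bibitem[B]{B} G.~R. Burton, {\em Global nonlinear stability for steady ideal fluid flow in bounded planar domains}, Arch. Ration. Mech. Anal. {\bf 176} (2005), 149--163.

\bibitem[CCDV]{CCDV} G. Cao-Labora, M. Colombo, M. Dolce, P. Ventura, {\em Instability of two-dimensional Taylor--Green vortices}, arXiv:2601.23040.

\bibitem[CPV]{CPV} S. Cuccagna, D. Pelinovsky, V. Vougalter, {\em Spectra of positive and negative energies in the linearized NLS problem}, Comm. Pure Appl. Math. {\bf 58} (2005), 1--29.

\bibitem[G]{G} M. Grillakis, {\em Analysis of the linearization around a critical point of an infinite dimensional Hamiltonian system}, Comm. Pure Appl. Math. {\bf 43} (1990), 299--333.

\bibitem[GS]{GS} I.~C. Gohberg, E.~I. Sigal, {\em An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e}, Math. USSR Sb. {\bf 13} (1971), 603--625.

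\bibitem[H]{H} L. H\"ormander, {\em Linear Partial Differential Operators}, Springer, 1963.

\bibitem[HM]{HM} M. Had\v zi\'c, M. Moreno, {\em On absence of embedded eigenvalues and stability of BGK waves}, preprint, 2024.

\bibitem[K]{K} W. Thomson (Lord Kelvin), {\em On the stability of steady and of periodic fluid motion}, Phil. Mag. {\bf 23} (1887).

\bibitem[L1]{L1} Z. Lin, {\em Some stability and instability criteria for ideal plane flows}, Comm. Math. Phys. {\bf 246} (2004), 87--112.

\bibitem[L2]{L2} Z. Lin, {\em Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004), 2147--2178.

\bibitem[LLZ]{LLZ} S. Liao, Z. Lin, H. Zhu, {\em On the stability and instability of Kelvin--Stuart cat's eye flows}, preprint, 2023.

\bibitem[LV]{LV} Y. Latushkin, S. Vasudevan, {\em Eigenvalues of the linearized 2D Euler equations via Birman--Schwinger and Lin's operators}, arXiv:1802.01813.

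\bibitem[LZ]{LZ} Z. Lin, C. Zeng, {\em Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. {\bf 275} (2022), no.~1347.

\bibitem[M]{M} J. Moser, {\em The analytic invariants of an area-preserving mapping near a hyperbolic fixed point}, Comm. Pure Appl. Math. {\bf 9} (1956), 673--692.

\bibitem[MS]{MS} L.~D. Meshalkin, Ya.~G. Sinai, {\em Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. {\bf 25} (1961), 1700--1705.

\bibitem[P]{P} L.~S. Pontryagin, {\em Hermitian operators in spaces with indefinite metric}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 8} (1944), 243--280.

\bibitem[SL]{SL} R. Shvydkoy, Y. Latushkin, {\em Essential spectrum of the linearized 2D Euler equation and Lyapunov--Oseledets exponents}, arXiv:math-ph/0306026.

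\bibitem[SM]{SM} D.~A. Schecter, M.~T. Montgomery, {\em Damping and pumping of a vortex Rossby wave in a monotonic cyclone}, Phys. Fluids {\bf 16} (2004), 1334--1348.

\bibitem[WG]{WG} G. Wolansky, M. Ghil, {\em An extension of Arnol'd's second stability theorem for the Euler equations}, Physica D {\bf 94} (1996), 161--167.

\end{thebibliography}

\end{document}
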